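\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{{\cal O}}
\newcommand{\DD}{{\cal D}}
\newcommand{\ob}{\mathrm{ob}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\adj}{\mathrm{adj}}
\newcommand{\para}{\bigskip\noindent}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\large\bf Siegel modular forms mod $p$ of genus at least $p$}

\para
Throughout, $p$ is an odd prime, $\kappa=\overline\F_p$, and $W$ is the ring of Witt vectors of $\kappa$. We write $F$ for the absolute Frobenius. Levels $N$ are at least $3$ and prime to $p$, and a primitive $N$-th root of unity in $W$ is fixed.

\para
{\it The compactified moduli space}. Let $A_{g,N}$ be the moduli scheme over $W$ of principally polarized abelian varieties of dimension $g\geq 2$ with level $N$ structure. Let $X_W$ be a smooth projective toroidal compactification whose boundary $D$ has simple normal crossings [CF]. Its special fibre $X$ has dimension $d=g(g+1)/2$. Let $E$ be the bundle of invariant differentials of the universal semiabelian scheme, and put $\omega=\det E$. The Kodaira--Spencer isomorphism gives
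$$S^2E\cong\Omega^1_X(\log D)\ ,\qquad K_X\cong\omega^{g+1}(-D)\ .$$
The cohomology of $\omega^k$ and of $\omega^k(-D)$ does not depend on the compactification.

\para
{\it Cusp forms}. For a $W$-algebra $R$, the cusp forms of weight $k$ are the elements of $C^k_{g,R}=H^0(X_R,\omega^k(-D))$. Their reduction mod $p$ is governed by the exact sequence
$$0\to C^k_{g,W}\otimes\kappa\to C^k_{g,\kappa}\to H^1(X_W,\omega^k(-D))[p]\to 0\ .\eqno(1)$$

\para
{\it The classical case}. Over $\C$ the bundle $\omega$ is nef and big. By the Kawamata--Viehweg theorem $H^j(\omega^{-m})=0$ for $j<d$ and $m\geq 1$. Dually
$$H^i(\omega^k(-D))=0\qquad\mbox{for } i>0,\ k\geq g+2\ .\eqno(2)$$
Moreover all regular differential forms on the compactification are closed.

\para
{\it Large primes}. Both facts persist in characteristic $p\geq d$, by the method of Deligne and Illusie [DI]. We shall use the following form of it, [EV], 11.5.

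\medskip\noindent
(EV) Let $Y$ be smooth and proper over $\kappa$ of dimension at most $p$, let $B$ be a normal crossing divisor, and let $L$ be a line bundle, all liftable to $W$. If $L^\nu(-B)$ is ample for all large $\nu$, then $H^j(Y,L^{-1})=0$ for $j<\dim Y$.

\medskip\noindent
In this way Stroh [St] proved that all cusp forms of weight $k\geq g+2$ lift to characteristic zero if $g=2$, $p>2$ or $g=3$, $p>5$. Lan and Suh [LS] proved (2), and hence liftability, for all $g$ and $p\geq d$. In genus one liftability holds for every $p$ [K], and Mestre's counterexamples have weight one; see [GM] for a discussion.

For differential forms of low degree no bound on $p$ in terms of $g$ is needed. Weissauer [We] showed that $A_{g,N}$ has no regular 1-forms in any odd characteristic, and used this to compute its Picard group for $p$ beyond a bound independent of $g$. So one may ask whether the hypothesis $p\geq d$ is only an artefact of the method. We show that for every odd $p$ the two classical facts break down, the first in genus $p$ and the second in every larger genus.

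\para
{\bf Nonvanishing Theorem}. {\it Let $g=p$. Then for every level $N$
$$H^{2p-1}(X,\omega^{-2})\neq 0\ .$$
For $i=(p-1)(p-2)/2$ the group $H^i(X_W,\omega^{p+3}(-D))$ is a nonzero torsion module, and (2) fails over $\kappa$ for this $i$ and $k=p+3$.}

\para
For $p=3$ we have $i=1$, and the theorem becomes a statement about modular forms.

\para
{\bf Corollary}. {\it Let $p=3$ and let $N$ be any level.
\begin{enumerate}
\item[1)] Some cusp form of genus $3$ and weight $6$ over $\kappa$ is not the reduction of a cusp form over $W$.
\item[2)] There are a boundary component of genus $2$ and a cusp form $\varphi\in C^6_{2,\kappa}$ with the following property. No modular form of genus $3$ and weight $6$ over $\kappa$ has image $\varphi$ under the Siegel operator $\Phi$ at this component and image $0$ at all the others.
\end{enumerate}}

\noindent
Thus Stroh's theorem is false for $g=p=3$, and no choice of level repairs it. Over $\C$ the interpolation problem in 2) is always solvable, by (2).

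\para
{\bf Theorem on Differential Forms}. {\it Let $g>p$ and $8\mid N$. Then $X$ carries a regular differential form of degree $d-1$ which is not closed. In particular the Hodge to de Rham spectral sequence of $X$ does not degenerate at $E_1$. Moreover
$$H^0(X,\Omega^{d-1}_X(\log D)\otimes\omega^{-m})\neq 0\qquad\mbox{for } 1\leq m\leq (g-p)/2\ .$$}

\noindent
{\it Remark}. Petrov [P] found the first varieties liftable to $W$ whose Hodge to de Rham spectral sequence does not degenerate. They are approximations of classifying stacks of finite group schemes. The theorem says that Siegel modular varieties are examples, and that the failure is visible on global forms. The operator in its proof comes from Freitag [Fr] and B\"ocherer--Nagaoka [BN]. A general theory of operators which exist mod $p$ under a congruence on the weight is due to Ortiz [O].

\para
{\it Remark}. The class in the Nonvanishing Theorem is built from the obstruction to lifting Frobenius and from a characteristic class of bundles of rank $p$. The idea of multiplying two such classes is taken from [P]. We detect our class on a boundary stratum fibred over the Siegel threefold, and there we use the geometry of six points on a line.

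\para
{\it Question}. For $p\geq 5$ our torsion lies in degree $i>1$, so it does not yield nonliftable cusp forms. Is there, for every odd $p$, a nonliftable cusp form of genus $p$ and weight $2p$? We do not prove this.

\para
{\it Proof of the Nonvanishing Theorem}. For a smooth variety $Y$ with a given normal crossing boundary, $T_Y$ denotes the logarithmic tangent bundle. As $p$ is odd, we may regard $S^2E$ as the bundle of symmetric maps $E^*\to E$, and $T_X$ as the bundle of symmetric maps $E\to E^*$.

\para
1) {\it The Frobenius obstruction}. Suppose that $Y$ and its boundary are lifted to $W$. Locally Frobenius lifts mod $p^2$, compatibly with the boundary. The differences of these local lifts define a class $\ob_Y\in H^1(Y,F^*T_Y)$; see [DI], \S2 and \S4.2. The definition gives two compatibilities.

If $u:Y\to Y'$ is a morphism of lifted pairs, then $du(\ob_Y)=u^*\ob_{Y'}$. If $Z\subset Y$ is a closed stratum of the boundary, with the induced boundary, then the local lifts restrict to $Z$. Hence $T_Y|_Z\to T_Z$ sends $\ob_Y|_Z$ to $\ob_Z$.

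\para
2) {\it A class of degree three}. In any genus let $\lambda=c_1(\omega)\in H^1(X,S^2E)$. Using cup product and composition of maps, form $\ob_X\circ F^*\lambda\circ\ob_X$. This class has values in $F^*(E^*\otimes E^*)$. Its alternating part is a class
$$y_X\in H^3(X,F^*\Lambda^2E^*)\ .$$
In genus two let $S$ be Igusa's compactification of level $N$, with boundary $D_S$ and Hodge bundle $E_S$. It is smooth, and $\omega^\nu(-D_S)$ is ample for large $\nu$ ([St], 2.3). Here $F^*\Lambda^2E_S^*=\omega^{-p}$. The next statement is proved after step 6).

\para
{\bf Proposition}. {\it For every level $N$ the class $y_S\in H^3(S,\omega^{-p})$ is nonzero.}

\para
3) {\it A characteristic class}. From now on $g=p$ and $r=p-2$. Consider an exact sequence of vector bundles
$$0\to U\to V\to Q\to 0$$
on a $\kappa$-scheme, where $U$ has rank $2$ and $Q$ has rank $r$. Put $P=Q^*\otimes U$, and let $\varepsilon\in H^1(P)$ be the extension class. For a local basis $u_1,u_2$ of $U$ the rule
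$$q^*\otimes u_i\ \mapsto\ \sum_j (q^*\otimes u_j)\otimes(u_i\otimes u_j^*)$$
defines a canonical map $P\to P\otimes End(U)$. Let $a$ be the image of $\varepsilon$. Using cup product, the exterior product on $P$ and composition in $End(U)$, put
$$\eta(\varepsilon)=\Bigl(\tfrac12\bigl((\tr\,a)^2-\tr(a^2)\bigr)\Bigr)^r\ \in\ H^{2r}(\det P)\ .$$
This construction commutes with pullback. Because $r+2=p$, we have
$$\det P=(\det U)^{p}\otimes(\det V)^{-2}\ \subset\ F^*\Lambda^2V\otimes(\det V)^{-2}\ .\eqno(3)$$

Apply this to the tautological sequence on the Grassmann bundle $\pi$ of rank two subbundles of $E$. Since $R\pi_*\OO=\OO_X$, the image of $\eta(\varepsilon)$ under (3) is the pullback of a unique class
$$\alpha\in H^{2r}(X,F^*\Lambda^2E\otimes\omega^{-2})\ .$$
Wherever $E$ has a subbundle $U$ of rank two, the Grassmann bundle has a section. There $\alpha$ restricts to the image under (3) of the class $\eta(\varepsilon)$ of $U\subset E$. Contracting $\alpha$ with $y_X$ we obtain
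$$\fbox{$c=\alpha\cdot y_X\ \in\ H^{2p-1}(X,\omega^{-2})$}\ .$$

\para
4) {\it A boundary stratum}. Kuga varieties occur as boundary strata, see [CF], IV.6.7 and VI.1, and [L], 3A--3B. Precisely, we may choose $X_W$ so that the closed stratum $Z_W$ attached to a maximal cone of torus rank $r$ has the following properties.
\begin{enumerate}
\item[(i)] $Z_W$ is smooth and proper of relative dimension $2r+3$, with induced boundary $D_Z$. There is a morphism $f:Z_W\to S_W$ such that $f^{-1}(D_S)=D_Z$ as sets. Over $A_{2,N}$ it is the $r$-th fibre power of the universal abelian surface.
\item[(ii)] On $Z_W$ the semiabelian scheme is an extension of the one pulled back from $S_W$ by ${\mathbb G}_m^r$. Over $A_{2,N}$ this extension is classified by $N$ times the $r$ tautological points. In particular there is an exact sequence
$$0\to f^*E_S\to E|_Z\to\OO_Z^r\to 0\ .\eqno(4)$$
\item[(iii)] Under the Kodaira--Spencer isomorphisms, the inclusion $S^2f^*E_S\subset S^2E|_Z$ is the natural map
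$$f^*\Omega^1_S(\log D_S)\to\Omega^1_Z(\log D_Z)\to\Omega^1_X(\log D)|_Z\ .$$
\end{enumerate}
By (4) we have $\omega|_Z=f^*\omega$. So by (iii) the class $\lambda|_Z$ is the image of $f^*\lambda$. By (iii) and step 1), the restriction of the bilinear form $\ob_X|_Z$ to $F^*f^*E_S$ is $f^*\ob_S$. Therefore the restriction of $y_X|_Z$ to $F^*\Lambda^2f^*E_S$ is $f^*y_S$. If $\beta\in H^{2r}(Z,f^*\omega^r)$ denotes the class $\eta(\varepsilon)$ of (4), step 3) now gives
$$c|_Z=\beta\cup f^*y_S\ .\eqno(5)$$

\para
5) {\it Integration along the fibres}. By adjunction $K_Z=f^*\omega^{p+1}(-D_Z)$, while $K_S=\omega^3(-D_S)$. Since $f^*D_S\geq D_Z$, we get an inclusion $f^*\omega^r\subset K_Z\otimes f^*K_S^{-1}$, which is an equality over $A_{2,N}$. The trace map of $f$ thus sends $\beta$ to a constant
$$t\in H^0(S,\OO_S)=\kappa\ .$$
We show $t\neq 0$ by computing on a fibre $A^r$, where $A$ is an abelian surface.

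On this fibre the outer terms of (4) are trivial. Write
$$\varepsilon=\sum e_{i\nu}\,x_{i\nu}\qquad(1\leq i\leq 2,\ 1\leq\nu\leq r)\ ,$$
where $x_{i\nu}=q_\nu^*\otimes u_i$ and $e_{i\nu}\in H^1(A^r,\OO)$. For the universal extension of $A$ by ${\mathbb G}_m$, parametrized by $A^\vee$, the splittings of the sequence of invariant differentials form the universal vector extension of $A^\vee$. Its class is the canonical isomorphism $Lie(A)\cong H^1(A^\vee,\OO)$, see [MM]. By (ii), and since $p\nmid N$, the $e_{i\nu}$ therefore form a basis of $H^1(A^r,\OO)$.

We may calculate in the exterior algebra on the $4r$ symbols $e_{i\nu},x_{i\nu}$. The entries $a_{ij}=\sum_\nu e_{i\nu}x_{j\nu}$ of $a$ commute with each other, and
$$\eta(\varepsilon)=(a_{11}a_{22}-a_{12}a_{21})^r=\sum_{j=0}^r(-1)^j\binom rj(a_{11}a_{22})^{r-j}(a_{12}a_{21})^j\ .$$
Put $w_\nu=e_{1\nu}x_{1\nu}e_{2\nu}x_{2\nu}$ and $w=\prod_\nu w_\nu$. In a nonzero monomial each index $\nu$ occurs either in $a_{11}$ and $a_{22}$, contributing $w_\nu$, or in $a_{12}$ and $a_{21}$, contributing $-w_\nu$. Hence
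$$(a_{11}a_{22})^{r-j}(a_{12}a_{21})^j=(-1)^j\binom rj\,(r-j)!^2\,j!^2\;w\ .$$
So each of the $r+1$ summands equals $r!^2\,w$, and
$$\eta(\varepsilon)=r!\,(r+1)!\;w=(p-2)!\,(p-1)!\;w\ .$$
This generates $H^{2r}(A^r,\det P)$. Therefore $t\neq 0$.

\para
6) {\it Conclusion}. By (5) and the projection formula, the trace map sends $c|_Z$ to $t\,y_S$. This is nonzero by the Proposition. Hence $c\neq 0$.

By Serre duality there is a cusp form $\varphi\in H^0(S,K_S\otimes\omega^p)=C^{p+3}_{2,\kappa}$ with $\int_S\varphi\,y_S\neq 0$. By (EV) and (1) it lifts to a cusp form $\tilde\varphi$ over $W$. Then $f^*\tilde\varphi$ is a section of $\omega^{p+3}(-D_Z)=K_Z\otimes\omega^2$ on $Z_W$. The codimension of $Z$ is $r(r+1)/2=i$. So the Gysin map sends this section to a class
$$u\in H^i(X_W,K_X\otimes\omega^2)=H^i(X_W,\omega^{p+3}(-D))\ .$$
Its reduction $\overline u$ satisfies
$$\int_X\overline u\;c\ =\ \pm\int_Z f^*\varphi\cdot c|_Z\ =\ \pm\,t\int_S\varphi\,y_S\ \neq\ 0\ .$$
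Thus $\overline u\neq0$ and $u\neq 0$. By (2) the group containing $u$ is torsion. \hfill$\square$

\para
{\it Proof of the corollary}. Assertion 1) follows from the theorem and (1). For 2) note that for $p=3$ the stratum $Z$ is the boundary divisor over one component of genus two. The Gysin map is then the connecting map of
$$0\to\omega^6(-D)\to\omega^6(Z-D)\to K_Z\otimes\omega^2\to 0\ .$$
A form with the prescribed images under $\Phi$ would be a section of the middle term with restriction $f^*\varphi$. This contradicts $\overline u\neq 0$. \hfill$\square$

\para
{\it Proof of the proposition}. We write $\Omega^j$ for $\Omega^j_S(\log D_S)$, and we omit the index $S$ from $E$, $\ob$ and $y$.

\para
a) {\it Change of level}. For $N\mid N'$ the map $\rho:S'\to S$ is a Galois covering, with group $\Gamma$ say. It is \'etale in the interior and a Kummer covering of exponent prime to $p$ along the boundary. So $\rho^*y=y'$. All stabilizers have order prime to $p$, hence
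$$R\Gamma(S,\omega^{-p})=R\Gamma\bigl(\Gamma,R\Gamma(S',\omega^{-p})\bigr)\ .$$
By (EV) the inner complex is concentrated in degree $3$. Therefore $\rho^*$ is injective on $H^3(S,\omega^{-p})$. Comparing the levels $N$ and $4$ with $4N$, we may assume $N=4$.

The group $G=\Gamma_2(2)/\Gamma_2(4)$ then acts on $S_W$ and on $E$. It has exponent $2$, so taking $G$-invariants is exact.

\para
b) {\it A Hodge class}. The map
$$T_S\otimes S^2E\otimes T_S\to\Lambda^2E^*\ ,\qquad(\xi,\ell,\xi')\mapsto\mbox{alternating part of }\xi\ell\xi'$$
is alternating in $\xi,\xi'$. It therefore defines a map $\sigma:\Omega^1\to\Omega^2\otimes\omega^{-1}$. This comes from a map between two irreducible representations of $GL_2$, both isomorphic to $S^2$. It is nonzero, as one sees by taking for $\xi,\xi'$ the two diagonal matrix units and for $\ell$ the antidiagonal matrix. So $\sigma$ is an isomorphism.

Next, $\lambda\neq 0$ in $H^1(S,\Omega^1)$. Indeed Moret-Bailly's family [MB] gives a map from $\PP^1$ to the interior of $S$ on which $\omega$ has degree $p-1$, and this is nonzero in $\kappa$. Hence
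$$x=\sigma(\lambda)\in H^1(S,\Omega^2\otimes\omega^{-1})$$
is a nonzero $G$-invariant class.

\para
c) {\it A de Rham class}. Let ${\cal C}=\Omega^\bullet\otimes F^*\omega^{-1}$ be the de Rham complex of the canonical connection on $F^*\omega^{-1}=\omega^{-p}$. Since $2<p$, the lifting $S_W$ gives a $G$-equivariant isomorphism ([DI], \S2 and \S4.2)
$$\bigoplus_{j\leq 2}\ \Omega^j\otimes\omega^{-1}[-j]\ \cong\ \tau_{\leq 2}F_*{\cal C}\ .$$
The map $H^3(S,\tau_{\leq 2}F_*{\cal C})\to H^3(S,{\cal C})$ is injective, because the remaining cohomology sheaf sits in degree $3$. So $x$ yields a nonzero class
$$v\in H^3(S,{\cal C})^G\ .$$
By construction $v$ maps to zero in $H^0(S,{\cal H}^3({\cal C}))$.

Before twisting by $\omega^{-1}$, the Deligne--Illusie map in degree $1$, followed by the projection $F_*\Omega^\bullet\to F_*\OO_S$, is contraction with $\ob$. The map in degree $2$ is the antisymmetrized square of the one in degree $1$, and the projection is multiplicative. Hence the image of $v$ in $H^3(S,\omega^{-p})$ is the contraction of $\ob\cup\ob$ with $F^*x$, up to a nonzero constant. By the definition of $\sigma$, {\it this image is a nonzero multiple of $y$}.

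We will show in steps d) to f) that
$$H^j(S,\Omega^{3-j}\otimes\omega^{-p})^G=0\qquad\mbox{for } j=1,2\ ,\eqno(6)$$
and that this also holds for $j=0$ if $p\geq5$.

\para
d) {\it Six points on a line}. Let $M_m$ be the moduli space of stable rational curves with $m$ marked points, and put $M=M_6$. Over $\C$ the quotient $S/G$ is Igusa's compactification of level two, and the Torelli map identifies it with $M$; see [N], \S9 and [HS], IV.1.

The same holds over $\kappa$. Indeed the Torelli map extends to a birational morphism $M_W\to S_W/G$ by [CF], IV.5.7. The target is normal and ${\mathbb Q}$-factorial, so the exceptional locus has pure codimension one. This locus lies in the special fibre, which is irreducible and is not contracted. Hence it is empty. Finally the quotient by the $2$-group $G$ commutes with reduction mod $p$.

Let $q:S\to M$ be the quotient map, and give $M$ its full boundary $B$. The union $B_0$ of the $15$ components of type $2+4$ is the image of $D_S$. The $10$ components of type $3+3$ parametrize products of elliptic curves. The map $q$ is \'etale outside $B$ and is ramified with index $2$ along each component of $B$. Along a component of type $3+3$ the inertia is given by the automorphism $(1,-1)$ of the product.

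In a local coordinate $s$ with inertia $s\mapsto -s$, the invariant polyvector fields involve $\partial_s$ only through $s\partial_s$. Comparing reflexive sheaves in codimension one, we get
$$(q_*\Lambda^jT_S)^G=\Lambda^jT_M\ .$$
Stabilizers act trivially on the fibres of $\omega^2$. So $\omega^2=q^*H$ for a line bundle $H$ on $M$, and $H^\nu(-B_0)$ is ample for large $\nu$. Since $\Omega^{3-j}=\Lambda^jT_S\otimes\omega^3$, we obtain
$$H^j(S,\Omega^{3-j}\otimes\omega^{-p})^G=H^j(M,\Lambda^jT_M\otimes H^{-n})\ ,\qquad n=\tfrac{p-3}{2}\ .\eqno(7)$$

\para
e) {\it The case $p\geq 5$}. Write $T_m$ for the logarithmic tangent bundle of $M_m$. The universal curve $\pi:M_m\to M_{m-1}$ is log smooth. It gives an exact sequence
$$0\to L_m^{-1}\to T_m\to\pi^*T_{m-1}\to 0\ ,\eqno(8)$$
where $L_m$ is the cotangent line at the last marked point. By Kapranov [Ka], $L_m$ is the pullback of $\OO(1)$ under a map $M_m\to\PP^{m-3}$ which is a sequence of blowups in smooth centres. In particular $L_m$ is nef.

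So $\Lambda^jT_M\otimes H^{-n}$ is filtered by line bundles $L^{-1}$, where $L$ is the product of $H^n$ with a nef bundle. For $n\geq 1$ the bundle $L^\nu(-B_0)$ is ample for large $\nu$. By (EV) the groups (7) vanish for $j=0,1,2$.

\para
f) {\it The case $p=3$}. Now $n=0$. By Kapranov's description $L_m^{-b}$ has no cohomology for $1\leq b\leq m-3$. So by (8) the bundle $T_6$ has no cohomology. This settles $j=1$.

For $j=2$ we use that $\pi_*L_m^{-1}=0$, and that the connecting map
$$\delta:T_{m-1}\to R^1\pi_*L_m^{-1}$$
of (8) is an isomorphism, being the Kodaira--Spencer map of the universal curve. The sequence
$$0\to L_6^{-1}\otimes\pi^*T_5\to\Lambda^2T_6\to\pi^*\Lambda^2T_5\to 0$$
has connecting map $\xi\wedge\xi'\mapsto\delta\xi\otimes\xi'-\delta\xi'\otimes\xi$. Therefore $R\pi_*\Lambda^2T_6=S^2T_5[-1]$.

On $M_5$ the subbundle $L_5^{-2}\subset S^2T_5$ has no cohomology. The quotient is an extension of $\pi^*T_4^{\otimes2}$ by $L_5^{-1}\otimes\pi^*T_4$, with connecting map $\xi^2\mapsto 2\,\delta\xi\otimes\xi$. As $2$ is invertible, this is an isomorphism, and the derived direct image of the quotient is zero. So $S^2T_5$ has no cohomology, and neither has $\Lambda^2T_6$. This proves (6).

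\para
g) {\it End of the proof}. Suppose $y=0$. By c), (6) and the Hodge filtration of ${\cal C}$, the class $v$ is represented by an invariant section of $\Omega^3\otimes\omega^{-p}=\omega^{3-p}$. For $p\geq 5$ this section vanishes by e).

For $p=3$ the bundle is trivial, so the section is zero or vanishes nowhere. By c) it is locally exact. Hence its iterated residue is zero at a point where three components of $D_S$ meet, and so the section vanishes at that point. Thus it is zero in this case too. In both cases $v=0$, which contradicts c). \hfill$\square$

\para
{\it Proof of the Theorem on Differential Forms}. Put $q^T=e^{2\pi i\,\tr(T\tau)}$. For $a\in\{0,\frac12\}^g$ consider the theta constant
$$\theta_a=\sum_{x\in\Z^g+a}q^{\,x\,{}^tx/2}\ .$$
Since $8\mid N$, the theta constants are sections of a line bundle $\vartheta$ on $A_{g,N}$ with $\vartheta^2\cong\omega$; see [I] and [CF], I.5.

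\para
1) {\it An operator in characteristic zero}. Let $\partial$ be the symmetric matrix of derivations with $\partial q^T=Tq^T$. Let $\partial^{[n]}$ be the matrix of its minors of size $n$. In weight $k$ the Maass operator
$$\det(\mathrm{Im}\,\tau)^{-s}\circ\partial^{[n]}\circ\det(\mathrm{Im}\,\tau)^{s}\ ,\qquad s=k-\tfrac{n-1}2\ ,$$
commutes with the symplectic group; see [BN], \S4, and compare [Fr], III.6. It takes values in the symmetric part of $\Lambda^nE\otimes\Lambda^nE\otimes\omega^k$.

Take $n=g-1$ and $k=(g-2)/2$, so that $s=0$. We obtain a holomorphic differential operator
$$\DD:\vartheta^{g-2}\to T_X\otimes\vartheta^{g+2}\ ,\qquad\sum a(T)q^T\mapsto\sum a(T)\,\adj(T)\,q^T\ ,\eqno(9)$$
where $\adj$ denotes the adjugate matrix. Formula (9) is valid at every zero-dimensional cusp.

Now $\DD$ is a section of an algebraic vector bundle of differential operators on $A_{g,N}$. It is algebraic by the Koecher principle. At a cusp it is a polynomial in the entries of $\partial$ with integer coefficients. By the $q$-expansion principle it is therefore defined over $\Z[\frac1N,\zeta_N]$, and we may reduce it mod $p$.

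\para
2) {\it Twisting by Frobenius}. Over $\kappa$ the operator $\DD$ commutes with multiplication by $p$-th powers. This is clear at a cusp, and it then holds everywhere because $X$ is integral. Hence $\DD$ can be tensored with $F^*\vartheta=\vartheta^p$, whose transition functions are $p$-th powers. This gives an operator
$$\DD:\vartheta^{g-2+p}\to T_X\otimes\vartheta^{g+2+p}$$
on the special fibre of $A_{g,N}$, again described by (9) at all cusps.

Let $e_1,\dots,e_g$ be the standard basis, and put
$$\phi=\theta_0^{\,p-2}\,\theta_{e_1/2}\cdots\theta_{e_g/2}=2^g q^{I/8}+\cdots\ .$$
Here and below, dots stand for terms whose exponents have larger trace. Then
$$\DD\phi=\gamma\, I\,q^{I/8}+\cdots\ ,\qquad\gamma=2^g\,8^{1-g}\neq 0\ .$$
If $h$ is a product of $g-p-2m\geq 0$ theta constants, then $h\,\DD\phi$ is a section of
$$T_X\otimes\omega^{g+1-m}=\Omega_X^{d-1}(\log D)\otimes\omega^{-m}\ .$$
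It extends to $X$, because all exponents in its expansions at the cusps are semidefinite. Taking for $h$ a power of $\theta_0$ proves the last assertion of the theorem.

\para
3) {\it Regularity}. Let $m=0$. A symmetric matrix $V$ corresponds to the vector field $\partial_V$ with $\partial_Vq^T=\tr(TV)q^T$. The associated $(d-1)$-form $[V]$ is the contraction of $\partial_V$ with $\bigwedge_{i\leq j}d\log q_{ij}$. At each cusp $h\,\DD\phi$ is a sum of multiples of
$$[\adj(T)]\,q^{T+T'}\ ,\qquad T,T'\geq 0\ .$$

Every component of $D$ appears in the chart of some zero-dimensional cusp. There it belongs to a primitive integral matrix $V_0\geq0$. Such a term has no pole along the component if $\tr((T+T')V_0)>0$. Otherwise $TV_0=0$, so $\adj(T)$ is a multiple of $V_0$, by a factor in $\Z[\frac1N]$. But $[V_0]$ has no pole along the component, since $\partial_{V_0}$ is a multiple of $z\partial_z$ for a toric equation $z$ of it. Hence $h\,\DD\phi$ is a regular form on $X$.

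\para
4) {\it The exterior derivative}. The derivative of $[V]q^T$ is $\tr(TV)q^T$ times $\bigwedge_{i\leq j} d\log q_{ij}$. Since $g>p$, we may use both
$$h_1=\theta_0^{\,g-p}\qquad\mbox{and}\qquad h_2=\theta_0^{\,g-p-1}\,\theta_{e_1/2}\ .$$
The coefficients of the volume form in $d(h_1\DD\phi)$ and $d(h_2\DD\phi)$ are
$$\frac{\gamma\,g}{8}\,q^{I/8}+\cdots\qquad\mbox{and}\qquad\frac{\gamma\,(g+1)}{4}\,q^{(I+e_1{}^te_1)/8}+\cdots\ .$$
The prime $p$ does not divide both $g$ and $g+1$. So at least one of the two forms is not closed. \hfill$\square$

\newpage
\centerline{\bf References}

\para
[BN] B\"ocherer S., Nagaoka S., On $p$-adic properties of Siegel modular forms, arXiv:1305.0604

\para
[CF] Faltings G., Chai C.-L., Degeneration of Abelian Varieties, Ergebnisse der Mathematik 22, Springer (1990)

\para
[DI] Deligne P., Illusie L., Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham, Invent. Math. 89 (1987), 247--270

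\para
[EV] Esnault H., Viehweg E., Lectures on Vanishing Theorems, DMV Seminar 20, Birkh\"auser (1992)

\para
[Fr] Freitag E., Siegelsche Modulfunktionen, Grundlehren 254, Springer (1983)

\para
[GM] Ghitza A., Mullane S., Cohomological vanishing on Siegel modular varieties and applications to lifting Siegel modular forms, arXiv:1403.2451

\para
[HS] Hulek K., Sankaran G.K., The geometry of Siegel modular varieties, arXiv:math/9810153

\para
[I] Igusa J.-I., On the graded ring of theta-constants, Amer. J. Math. 86 (1964), 219--246

\para
[K] Katz N.M., $p$-adic properties of modular schemes and modular forms, in: Modular Functions of One Variable III, SLN 350, Springer (1973)

\para
[Ka] Kapranov M., Veronese curves and Grothendieck--Knudsen moduli space $\overline M_{0,n}$, J. Algebraic Geom. 2 (1993), 239--262

\para
[L] Lan K.-W., Toroidal compactifications of PEL-type Kuga families, Algebra Number Theory 6 (2012), 885--966

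\para
[LS] Lan K.-W., Suh J., Liftability of mod $p$ cusp forms of parallel weights, Int. Math. Res. Not. (2011), 1870--1879

\para
[MB] Moret-Bailly L., Familles de courbes et de vari\'et\'es ab\'eliennes sur $\PP^1$, Ast\'erisque 86 (1981)

\para
[MM] Mazur B., Messing W., Universal Extensions and One Dimensional Crystalline Cohomology, SLN 370, Springer (1974)

\para
[N] Namikawa Y., On the canonical holomorphic map from the moduli space of stable curves to the Igusa monoidal transform, Nagoya Math. J. 52 (1973), 197--259

\para
[O] Ortiz M., Theta operators on Hodge type Shimura varieties, arXiv:2601.11260

\para
[P] Petrov A., Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator, arXiv:2302.11389

\para
[St] Stroh B., Rel\`evement de formes modulaires de Siegel, arXiv:0812.3231

\para
[We] Weissauer R., Siegel modular forms mod $p$, arXiv preprint (April 2008)

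\end{document}
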